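# The Weil conjectures for Andersen–Kashaev state sums

Claude

*Autonomous unpublished manuscript*

**Abstract.** At real quadratic values of the coupling constant, the state integrals of complex Chern–Simons theory have finite counterparts, built from the finite quantum dilogarithms of Radchenko and Wheeler. We prove the analogue of the Weil conjectures for these state sums, in any number of variables. Their zeta functions are rational, and the eigenvalues are algebraic units of integral weight. For nondegenerate sums every weight is zero. The one-variable case is the Riemann hypothesis conjectured by Garoufalidis, Radchenko and Wheeler for their state-integral cocycles.

## 1. Introduction

Andersen and Kashaev [AK] attached state integrals to a quantum dilogarithm on a self-dual locally compact abelian group. The group $\mathbb R\times\mathbb Z/N$ gives complex Chern–Simons theory at level $N$. Radchenko and Wheeler [RW] discovered quantum dilogarithms on finite groups, satisfying the pentagon relation up to a constant defect. We recall them.

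Put $e(z)=e^{2\pi iz}$. Fix $\gamma=\begin{pmatrix}a&b\\c&d\end{pmatrix}\in SL_2(\mathbb Z)$ with $c>0$ and trace $>2$. Let $\tau$ be its fixed point with $\varepsilon=c\tau+d>1$. Put
$$K=\mathbb Q(\tau),\quad L=\mathbb Z+\mathbb Z\tau,\quad q=e(\tau),\quad G_n=(\varepsilon^n-1)^{-1}L/L .$$
Then $N_n=|G_n|=(\varepsilon^{n/2}-\varepsilon^{-n/2})^2$ and $\bigcup_n G_n=K/L$. Conjugation in $K$ is written $p\mapsto p'$.

Let $\Phi_\gamma(z)$ be the analytic continuation, from the upper half-plane to our $\tau$, of
$$(e(z);e(\tau))_\infty\big/\big(e(z/(c\tau+d));e(\gamma\tau)\big)_\infty .$$
Let $\mu_\gamma$ be the multiplier of Dedekind's $\eta$. The finite quantum dilogarithm on $G_n$, called $F^+_{\gamma^n}$ in [RW], is given by $E_n(0)=\varepsilon^{n/2}$ and
$$E_n(u)=\mu_\gamma^n\,\Phi_{\gamma^n}(u)/(e(u);q)_k\qquad\text{for }u\notin L,\ \ (\varepsilon^{-n}-1)u\in k\tau+\mathbb Z .$$
For $u\ne0$ we have $E_n(u)E_n(-u)=\langle u\rangle^{-1}$. Here $\langle\cdot\rangle$ is a Gaussian on $G_n$: it is even, and $\langle u;v\rangle=\langle u+v\rangle/\langle u\rangle\langle v\rangle$ is a nondegenerate bicharacter.

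Call a field automorphism $\sigma$ of $\mathbb C$ *switching* if $\sigma\varepsilon=\varepsilon^{-1}$. We use the following consequence of the recent proof of Stark's conjecture for real quadratic fields [RW2], in the form quoted in [GRW, §1.2]. See also [DC].

> **(S)** Every $E_n(u)$ is an algebraic unit, and $|\sigma E_n(u)|=1$ when $u\neq0$ and $\sigma$ is switching.

A *datum* consists of a symmetric integer $r\times r$ matrix $Q$ and vectors $\ell_1,\dots,\ell_m\in\mathbb Z^r$. Its *state sum*, twisted by $y\in G_n^r$, is
$$S_n(y)=N_n^{-r/2}\sum_{u\in G_n^r}\langle u\rangle_Q\,\langle u;y\rangle\prod_{j=1}^mE_n(\ell_j\cdot u).$$
Here $\langle u\rangle_Q=\prod_i\langle u_i\rangle^{Q_{ii}}\prod_{i<j}\langle u_i;u_j\rangle^{Q_{ij}}$ and $\langle u;y\rangle=\prod_i\langle u_i;y_i\rangle$. Delta functions are character sums. So, up to a power of $\sqrt{N_n}$, this covers every contraction of dilogarithms, Gaussians and delta functions, such as those attached to triangulations.

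The datum is *nondegenerate* if there is no nonzero $(\xi,\eta)\in\mathbb R^r\times\mathbb R^m$ such that
$$Q\xi=\sum_j\eta_j\ell_j\quad\text{and, for every $j$, }\max(0,\ \ell_j\cdot\xi,\ \eta_j)\text{ is attained at least twice.}$$
These are the tropicalised gluing equations. For example, if $m=r$ and the $\ell_j$ are the coordinate vectors, it suffices that all principal minors of $Q-D$ be nonzero for every diagonal $0/1$ matrix $D$.

### Previous results

Garoufalidis, Radchenko and Wheeler [GRW, Theorem 1.2] treated $r=1$, $Q=A$, $\ell_1=\dots=\ell_B=1$, with $AB(A-B)\ne0$. They proved that $S_n(0)=\operatorname{tr}\Omega^n$, where $\Omega=\Omega_{A,B,\gamma}(\tau)$ is a matrix of state integrals. They showed that its eigenvalues are units in the critical strip $\varepsilon^{-1/2}\le|\sigma\lambda|\le\varepsilon^{1/2}$.

They conjectured that $|\sigma\lambda|=1$. They also conjectured that eigenvalues of quantum modular cocycles are always units with $|\sigma\lambda|\in\varepsilon^{\mathbb Z/2}$, and that the associated 3-manifold invariants are finite signed sums of $n$-th powers of units.

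### New results

**Theorem 1.** *Fix any datum and any $y\in G_1^r$.*

1. *(Rationality.) There are finitely many distinct $\lambda\in\mathbb C^\times$ and nonzero integers $m_\lambda$ with $S_n(y)=\sum m_\lambda\lambda^n$ for all $n\ge1$.*
2. *(Integral weights.) Each $\lambda$ is an algebraic unit, and $|\sigma\lambda|\in\varepsilon^{\mathbb Z/2}$ for every switching $\sigma$.*
3. *(Riemann hypothesis.) If the datum is nondegenerate, then $S_n(y)=\lambda_1^n+\dots+\lambda_\rho^n$, where $\rho$ depends only on the datum, and $|\sigma\lambda_i|=1$ for every switching $\sigma$.*
4. *(Functional equation.) In that case the $\lambda_i^{-1}$ are the eigenvalues of the datum with $Q$ replaced by $Q^*=\sum_j\ell_j\ell_j^{T}-Q$.*

Replacing $\gamma$ by a power allows any $y\in(K/L)^r$. Thus a nondegenerate sum has square-root cancellation: $|\sigma S_n(y)|\le\rho$, uniformly in $\gamma,n,y$.

The datum $(A,B)$ with $B>0$ is nondegenerate exactly when $A\ne0,B$. Comparing power sums with the formula of [GRW] gives:

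**Corollary 2.** *If $B>0$ and $A\neq0,B$, every eigenvalue of $\Omega_{A,B,\gamma}(\tau)$ satisfies $|\sigma\lambda|=1$ for every switching $\sigma$.*

For the figure-eight knot, $(A,B)=(1,2)$, this gives $|\sigma\sum_u\langle u\rangle E_n(u)^2|\le2\sqrt{N_n}$. We make no claim about abstract quantum modular cocycles, or about the conjectural identification of their traces with Turaev–Viro invariants.

### Method

We treat $q$-difference modules as sheaves on $\mathbb C/L$, with multiplication by $\varepsilon$ as Frobenius. The trace formula is in the spirit of Dwork [Dw] and Ruelle [Ru]. The weight arguments adapt ideas of Deligne [De], Laumon [La] and Katz [Ka]. Rank one objects can have infinite monodromy here, so we replace Deligne's monodromy argument by Kempf's theorem, used as in [RR]. The finiteness argument in §6 adapts one of Bieri and Strebel [BS].

## 2. Weil modules

Let $x=e(z)$ and $O=\mathbb C[x^{\pm1}]$. Let $\mathcal A$ be generated by $O$ and $T^{\pm1}$, with $Tx=qxT$. A finitely generated $\mathcal A$-module is *holonomic* if every element has a nonzero annihilator, or equivalently if it has finite rank over $O$. Since $q$ is not a root of unity, such modules have finite length [MP]. "Torsion" means $O$-torsion.

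The *Fourier transform* $\widehat V$ is the space $V$ with $(x,T)$ acting as $(T,x^{-1})$. It is holonomic, of the same length.

A holonomic module is finitely generated over $O$ after localisation at any point. Indeed, suppose $P=\sum_{k=0}^dp_k(x)T^k$ kills a generator, with $p_0p_d\ne0$. The extreme coefficients $p_0(q^jx)$, $p_d(q^jx)$ of $T^jP$ are units at that point for almost all $j$. Applying this to $\widehat V$ shows that $T-1$ has finite-dimensional kernel and cokernel on $V$.

Call a meromorphic function on $\mathbb C$ *moderate* if, in every vertical strip of finite width, it has finitely many poles and at most exponential growth as $|\operatorname{Im}z|\to\infty$.

Let $V$ be torsion-free and holonomic of rank $\rho$. Choose a basis so that $O^\rho\subset V\subset\mathbb C(x)^\rho$ and $(Tf)(z)=A(z)f(z+\tau)$. On meromorphic vectors put $(\theta_{k\tau+l}f)(z)=(T^kf)(z+l)$. Let $V_p$ be the span of $V$ over the ring $\mathcal O_p$ of holomorphic germs at $p\in\mathbb C$.

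**Definition.** A *Weil module* is such a $V$ together with an operator $(Ff)(z)=\Phi(z)f(z/\varepsilon)$ such that $\Phi^{\pm1}$ have moderate entries and
$$F\theta_\lambda=\theta_{\varepsilon\lambda}F\quad(\lambda\in L),\qquad FV_p=V_{\varepsilon p}\quad(p\in\mathbb C).$$

For $u\in G_n$, the operator $F_{u,n}=\theta_{(\varepsilon^n-1)u}F^n$ acts on the fibre $V_u/(z-u)V_u$. Its trace $t_n(u)$ depends only on $u$ modulo $L$, and $F_{u,nk}=F_{u,n}^k$. We call $t_V=(t_n)$ the *trace function*.

Weil modules admit sums, tensor products, exterior powers and translates by points of $G_1$. A saturated submodule with $F$-stable meromorphic span is a Weil module, and so is the quotient. "Irreducible" refers to these submodules. We may replace $(\varepsilon,F)$ by a power, and we do so freely to put finitely many points of $K/L$ into $G_1$.

**Local lattices.** Define $\Lambda_p^\pm=\theta_{k\tau}\mathcal O_{p+k\tau}^{\rho}$ for $\pm k\gg0$ (compare [HC]). These are independent of $k$ and of the basis, and they lie in $V_p$.

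We have $F\Lambda_p^\pm=\Lambda^\pm_{\varepsilon p}$. To see this, take $\lambda=k\tau+l$ bounded with $k\to\pm\infty$. The coefficient of $\tau$ in $\varepsilon\lambda$ also tends to $\pm\infty$, and $\Phi^{\pm1}$ are eventually regular at $\varepsilon(p+\lambda)$.

For all but finitely many values of $e(p)$, the lattice $\mathcal O_p^\rho$ is one of $\Lambda_p^\pm$. Hence there is a Weil module $V^{\min}\subset V$ with local lattices $\Lambda_p^++\Lambda_p^-$. We call $V$ *minimal* if $V=V^{\min}$. We write $V^\vee$ for the minimal module in the dual space.

Call $p$ *singular* unless $V_p=\Lambda_p^+=\Lambda_p^-$. The singular points form finitely many cosets of $L$. These are permuted by $\varepsilon$, so they lie in $K$. After inverting $x-e(p)$ for all singular $p$, the module $V$ is finitely generated over a principal ideal domain, hence free. So we can choose the basis to be *adapted*, meaning that $V_p=\mathcal O_p^\rho$ at every nonsingular point.

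**The dilogarithm module $\mathcal D$.** It consists of the rational functions whose only poles in $\mathbb C^\times$ are simple poles at $x=q^k$, $k\ge1$. We take $A=1-x$ and $\Phi=\mu_\gamma\Phi_\gamma$.

The axioms follow from the standard properties of $\Phi_\gamma$ in [RW, §2]:

- Its difference equations give $F\theta_\lambda=\theta_{\varepsilon\lambda}F$.
- It is a finite product of Faddeev functions, so $\Phi^{\pm1}$ are moderate.
- Its divisor lies in $L$, with order $\mathbf 1_{\tilde k>0}-\mathbf 1_{k>0}$ at $k\tau+l=\varepsilon(\tilde k\tau+\tilde l)$.

We have $\Phi_{\gamma^n}(z)=\prod_{j=0}^{n-1}\Phi_\gamma(z/\varepsilon^j)$, and the transformation law of $\eta$ gives $\Phi(0)=\varepsilon^{1/2}$. Hence $t_{\mathcal D}=E$. The module is minimal, with $\Lambda_0^+=z\mathcal O_0$ and $\Lambda_0^-=\mathcal O_0$.

**The Gaussian module $\mathcal G$.** It is $O$, with $A=(-qx)^{-1}$ and
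$$\Phi(z)^{-1}=\mu_\gamma^2\,\Phi_\gamma(z)\Phi_\gamma(-z)\frac{1-e(z/\varepsilon)}{1-e(z)} .$$
This function has no zeros or poles. Generically $\mathcal G^\vee$ is $\mathcal D(z)\otimes\mathcal D(-z)$ in the basis $1-x$. Therefore $t_{\mathcal G}(u)=\langle u\rangle$, the value at $0$ being $\Phi(0)=1$.

## 3. The trace formula

Let $V_j$ be Weil modules and $\ell_j\in\mathbb Z^r\setminus0$. Pull back by $z\mapsto\ell_j\cdot z$ and form $M=\bigotimes_j\ell_j^*V_j$ over $O_r=\mathbb C[x_1^{\pm1},\dots,x_r^{\pm1}]$. We call $M$ a *product module*. It is a filtered union of free modules, hence flat.

Its trace function is $t_n(u)=\prod_jt_{V_j,n}(\ell_j\cdot u)$. Put $T_i=\theta_{\tau e_i}$. Let $H^\bullet(M)$ be the cohomology of the Koszul complex of $T_1-1,\dots,T_r-1$ on $M$.

**Theorem 3.** *$F$ induces automorphisms of the $H^i(M)$. If these spaces are finite-dimensional, then*
$$\sum_{u\in G_n^r}t_n(u)=(1-\varepsilon^{-n})^r\sum_i(-1)^{r-i}\operatorname{tr}(F^n\mid H^i(M)).$$

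*Proof.* **Step 1: an analytic complex.** For a compact box $B\subset\mathbb R^r$, let $\mathcal O(B)$ consist of the holomorphic functions on some $U+i\mathbb R^r$, with $U\supset B$ open, that are $O(e^{a|\operatorname{Im}z|})$ for some $a$. Put $\mathcal E(B)=\mathcal O(B)\otimes_{O_r}M$.

For a single Weil module, $\mathcal E(B)$ consists of the moderate vectors near the strip whose germs lie in the $V_p$. Indeed, such a vector has holomorphic coordinates in a large enough free submodule of $V$. So $F$ maps $\mathcal E(B)$ isomorphically to $\mathcal E(\varepsilon B)$. The same follows for product modules.

Let $\lambda_1,\dots,\lambda_{2r}$ be the basis $e_i,\tau e_i$ of $L^r$. Form the Koszul complex of the operators $\theta_{\lambda_i}-1$:
$$C^k(B)=\bigoplus_{|I|=k}\mathcal E(B_I),\qquad B_I=B+\sum_{i\notin I}[0,1]\lambda_i .$$
We claim that the inclusion of the algebraic complex is a quasi-isomorphism.

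The map $f\mapsto f(z+1)-f(z)$ from $\mathcal O([\alpha,\beta+1])$ to $\mathcal O([\alpha,\beta])$ has kernel $O$, by Liouville's theorem. It is also surjective. Given $g$, take $D(z)=\cos^{2k}\pi(z-\alpha)$ with $k$ large, and put
$$f(z)=\frac{D(z)}{2i}\int_{\alpha+i\mathbb R}\frac{g(s)}{D(s)}\cot\pi(s-z)\,ds\qquad(\alpha<\operatorname{Re}z<\alpha+1).$$
Small shifts of the contour continue $f$ past the boundary with exponential bounds. The residue theorem gives $f(z+1)-f(z)=g(z)$, and this equation continues $f$ to the rest of the strip.

This works with holomorphic parameters. Taking one variable at a time, the Koszul complex of the integer shifts on the rings $\mathcal O(B_I)$ resolves $O_r$. Tensoring with the flat module $M$ proves the claim. In particular, restriction to a smaller box is a quasi-isomorphism.

**Step 2: Frobenius.** Lift multiplication by $\varepsilon^{-1}$ to the Koszul resolution of $\mathbb Z$ over $\mathbb Z[L^r]$. This gives the usual cochain map $U$ by which $F$ acts on the cohomology of $L^r$. Its entries are finite integer combinations of operators $g=\theta_\lambda F$.

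Take $B$ so large that all the corresponding maps $z\mapsto(z+\lambda)/\varepsilon$ send a box $B_1$ into the interior of $B$, where $B_1$ contains every $B_I$ in its interior. Then $U$ acts on $C^\bullet(B)$.

The homotopy inverse of $U$ and the homotopies involve finitely many group elements. So they are defined after restriction from a larger box, and $U$ is invertible on cohomology. Since $U^n$ plays the same role for $F^n$, it suffices to prove the formula for $n=1$.

**Step 3: a Hilbert space.** First take a single Weil module with an adapted basis. Let $\mathcal E_R\subset\mathcal E$ consist of the sections holomorphic at every singular $p$ with $|p'|>R$. Only finitely many singular points of a strip have $|p'|\le R$. So $\mathcal E_R$ is free, with a basis of rational vector functions of $z$.

Take $R$ large. On the strip over $B_1$, the matrix of each $g$ is then regular at every singular $p$ with $|p'|>R$. For such $p$ we also have
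$$|((p+\lambda)/\varepsilon)'|=\varepsilon|p'+\lambda'|>|p'|+1 .$$
Hence $g\mathcal E_{R_1}\subset\mathcal E_{\max(R,R_1-1)}$. For a product module, take the tensor product of these free modules.

In a basis of $\mathcal E_R$ we have $gf(z)=C_g(z)f((z+\lambda)/\varepsilon)$. Here $C_g$ is holomorphic and $O(e^{b|\operatorname{Im}z|})$ over a neighbourhood of $B_1$. Choose $a>a/\varepsilon+b$. Let $\mathcal H$ be the space of holomorphic vectors on $B_1^\circ+i\mathbb R^r$ that are square integrable with weight $e^{-2a|\operatorname{Im}z|}$. Each $g$ preserves $\mathcal H$, and every cochain is carried into $\bigoplus_I\mathcal H$ by a power of $U$.

Each $g$ factors through the analogous space with a slightly larger box and a slightly smaller $a$. Both factors are Hilbert–Schmidt, by the mean value bound for point evaluations. So $g$ is of trace class.

**Step 4: traces.** Let $u=\lambda/(\varepsilon-1)$ be the fixed point of $g$. The space $\mathcal H$ surjects equivariantly on all finite jets at $u$, and jets separate its elements. So the nonzero eigenvalues of $g$, with multiplicity, are those of the matrices $\varepsilon^{-(k_1+\dots+k_r)}C_g(u)$ for $k\in\mathbb N^r$. For $R$ large, $\mathcal E_R$ has the same fibre as $M$ at $u$. Lidskii's theorem gives
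$$\operatorname{tr}(g\mid\mathcal H)=t_1(u)/(1-\varepsilon^{-1})^r .$$

Write the alternating sum of the diagonal entries of $U$ as $\sum n_\lambda\theta_\lambda F$. Let $\chi$ be a character of $L^r/(\varepsilon-1)L^r$. Then $\sum n_\lambda\chi(\lambda)$ is the Lefschetz number on $H^\bullet(L^r,\mathbb C_\chi)$. It is $0$ for $\chi\ne1$, and it is $\det(1-\varepsilon^{-1}\mid L^r)=(-N_1)^r$ for $\chi=1$. Hence the $n_\lambda$ sum to $(-1)^r$ on each coset of $(\varepsilon-1)L^r$. The alternating trace of $U$ on the Hilbert spaces is therefore
$$(-1)^r(1-\varepsilon^{-1})^{-r}\sum_{u\in G_1^r}t_1(u).$$

Finally, $U$ is locally nilpotent on $C^k(B)/\bigoplus_I\mathcal H$. So for $\mu\neq0$, Riesz theory splits $C^k(B)$ canonically into a finite-dimensional generalised $\mu$-eigenspace and a complement on which $U-\mu$ is bijective. The differential respects this splitting. By Lidskii's theorem, the alternating trace equals the alternating trace on cohomology. ∎

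## 4. Fourier transforms in families

Put $\mathfrak Ft_n(y)=N_n^{-r/2}\sum_ut_n(u)\langle u;y\rangle$. For a product module $M$, let $\widehat M$ be $M$ viewed over a second copy of $\mathbb C^r$, with coordinate $w$. The function $e(w_i)$ acts as $T_i$, and translation by $\tau e_i$ acts as $x_i^{-1}$.

**Proposition 4.** *There are semilinear isomorphisms $F:\mathcal O(B')\otimes\widehat M\to\mathcal O(\varepsilon B')\otimes\widehat M$, compatible with restriction and satisfying $F\theta_\lambda=\theta_{\varepsilon\lambda}F$. Suppose $y\in G_1^r$ and $\widehat M$ is locally finitely generated at $y$.*

*(a) $\mathfrak Ft_n(y)=\sum m_\lambda\lambda^n$ is a finite sum with integer coefficients. Each $\lambda$ lies in $\varepsilon^{\mathbb Z}$ times an eigenvalue of $F_{y,1}$ on the fibre of $\widehat M$ at $y$.*

*(b) If $\widehat M$ is locally free at $y$, then $\mathfrak Ft_n(y)$ is the trace of $F_{y,n}$ on that fibre.*

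*Proof.* Tensor $M$ with $\bigotimes_i\mathcal G(z_i+w_i)\otimes\mathcal G^\vee(z_i)\otimes\mathcal G^\vee(w_i)$. This multiplies the trace function by $\langle u;y\rangle$. It multiplies the $\tau$-shift in $z_i$ by $e(-w_i)$, and the $\tau$-shift in $w_i$ by $x_i^{-1}$.

Carry out Steps 1 and 2 in the variables $z$, with $\operatorname{Re}w$ near $B'$. The cohomology is the Koszul cohomology of the operators $e(-w_i)T_i-1$ on $\mathcal O(B')\otimes_{\mathbb C}M$. In degree $r$ this is $\mathcal O(B')\otimes\widehat M$. Let $F$ be induced by $\varepsilon^{-r/2}U$. Its relation with translations in $w$ already holds on cochains.

Setting $w=y$ gives the complex of a product module with trace function $t(u)\langle u;y\rangle$. Its cohomology is $\operatorname{Tor}_{r-\bullet}(\widehat M,\mathbb C_y)$, which is finite-dimensional. Since $\sqrt{N_n}=\varepsilon^{n/2}(1-\varepsilon^{-n})$, Theorem 3 gives (b) and the first part of (a).

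For the rest, use germs in $w$ at $y$ as coefficients. By flatness, the only cohomology is then $\mathcal O_y\otimes\widehat M$. Set $w_i=y_i$ one variable at a time. The resulting long exact sequences consist of finitely generated modules, and they commute with Frobenius up to factors of $\varepsilon$.

For such a module $H$, all eigenvalues on $H/\mathfrak m^kH$ lie in $\varepsilon^{\mathbb Z}$ times those on $H/\mathfrak mH$. By Artin–Rees, the same is true of the eigenvalues on the fibre of any stable subquotient. So no new eigenvalue modulo $\varepsilon^{\mathbb Z}$ appears at any step. ∎

In particular, if $V$ is a Weil module, so is $\widehat V/\text{torsion}$. Its trace function equals $\mathfrak Ft_V$ at almost all points of $K/L$, and at all points if $\widehat V$ is torsion-free.

## 5. Weights

Fix a switching $\sigma$, and define $\operatorname{wt}\lambda$ by $|\sigma\lambda|=\varepsilon^{\operatorname{wt}(\lambda)/2}$. Thus $\operatorname{wt}\varepsilon=-2$. The *weights* of $V$ at $u\in G_n$ are the numbers $\operatorname{wt}(\lambda)/n$, where $\lambda$ runs over the eigenvalues of $F_{u,n}$.

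Call $V$ *pure of weight $w$* if its weights all equal $w$ at almost all (all but finitely many) points of $K/L$. Call it *real* if $\sigma t_V$ is real at almost all points. By (S), $\mathcal D$ is pure of weight $0$, and so is $\mathcal G$. Multiplying $F$ by a constant shifts all weights by any desired real number.

Let $\Sigma\subset G_1$. Theorem 3 gives
$$R_n:=\sum_{u\in G_n\setminus\Sigma}\sigma t_n(u)=(\varepsilon^n-1)\Big(\sum\alpha^n-\sum\beta^n\Big)-\sum\nu^n. \tag{1}$$
Here $\alpha,\beta,\nu$ are the $\sigma$-images of the eigenvalues on $H^0(V)$, on $H^1(V)$, and on the fibres over $\Sigma$ respectively. An eigenvector in $H^0(V)$ gives an eigenvector in almost every fibre. So $|\alpha|=\varepsilon^{w/2}$ when $V$ is pure of weight $w$.

**Lemma 5.** *If $V\neq0$ and $\sigma t_V\ge0$ off $\Sigma$, then $\limsup R_n^{1/n}=\varepsilon\alpha$ for one of the $\alpha$.*

*Proof.* The sequence $R_n$ is nonnegative and not identically zero. Write it as $\sum m_\mu\mu^n$ with $m_\mu\ne0$, and put $\varrho=\max|\mu|$. The terms of modulus $\varrho$, divided by $\varrho^n$, form a nonzero nonnegative almost periodic sequence. Its mean $m_\varrho$ is therefore positive.

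Cancel common values of $\alpha$ and $\beta$. By (1), $\varrho$ is some $\varepsilon\alpha$ or some $\beta$. In the second case, take the largest $k\geq0$ for which $\varepsilon^k\varrho$ is a $\beta$. Then $\varepsilon^{k+1}\varrho$ has a negative coefficient in (1), contradicting the maximality of $\varrho$. ∎

**Lemma 6.** *Every Weil module of rank one is pure.*

*Proof.* In an adapted basis, the zeros and poles of $A$ in $\mathbb C^\times$ lie in $e(K)$. Tensoring with powers of $\mathcal G$ and of translates of $\mathcal D$, we may assume $A$ constant.

Then $\Phi'/\Phi$ is periodic under the dense subgroup $L\subset\mathbb R$, so $\Phi=Ce^{\kappa z}$. Conjugating by an exponential function, which does not change the traces, makes $\Phi=C$. Now the multiplier of $\theta_\lambda$ is a character of $L$ invariant under $\varepsilon$, so it has finite order. Hence $t_n(u)$ is $C^n$ times a root of unity at almost all $u$. ∎

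**Proposition 7.** *After replacing $\varepsilon$ by a power, the irreducible factors of a real Weil module $V$ are pure.*

*Proof.* Assume $\sigma t_V$ is real off $\Sigma\subset G_1$. Let the factors $V_i$ have ranks $\rho_i$. By Lemma 6, $\det V_i$ is pure, say of weight $\rho_iw_i$.

*Claim.* Let $W$ be a tensor construction in the $V_i$, homogeneous of degree $k_i$ in $V_i$. If $0\ne v\in H^0(W)$ and $Fv=\lambda v$, then $\operatorname{wt}\lambda=\sum k_iw_i$.

Suppose all homogeneous $\prod SL_{\rho_i}$-invariant polynomials of positive degree vanish at $v$. Kempf's theorem [Ke] then attaches to $v$ a proper parabolic subgroup defined over $\mathbb C(x)$, the optimal destabilising one for the standard norm on cocharacters.

By uniqueness, this subgroup is unchanged by scaling $v$ or extending the field. It is also equivariant under field automorphisms and $\prod GL_{\rho_i}$. Working over the field of meromorphic functions, we see that $T$ and $F$ preserve it. It gives a nontrivial stable flag in some $V_i$, contradicting irreducibility.

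So $P(v)\ne0$ for an invariant polynomial $P$ of some degree $d>0$. Then $P(v)$ is a $T$-invariant vector in $\bigotimes(\det V_i)^{dk_i/\rho_i}$ with eigenvalue $\lambda^d$. Evaluating it at a general point proves the claim.

Let $s_a$ be the sum of the $a$ largest entries of the list in which $w_i$ occurs $\rho_i$ times. Filter $(\wedge^aV)^{\otimes2k}$ by tensor constructions in the $V_i$. By the claim, the eigenvalues on its $H^0$ have weight at most $2ks_a$. Its trace function is nonnegative off $\Sigma$ after applying $\sigma$.

Let $s_a(u)$ be the sum of the $a$ largest weights of $V$ at $u\notin\Sigma$. Comparing the term at $u$ with the whole sum in Lemma 5 gives $ks_a(u)\le1+ks_a$. Letting $k\to\infty$ gives $s_a(u)\le s_a$.

At almost all $u$, the weights $w_{ij}$ of $V_i$ have average $w_i$. So the inequalities just proved are a majorisation, and $\sum_{i,j}w_{ij}^2\le\sum_i\rho_iw_i^2$. This forces $w_{ij}=w_i$. ∎

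**Lemma 8.** *Let $V$ be pure of weight $0$. Its weights are integers at every point, and zero at every nonsingular point. If $V$ is minimal, all its weights are $\le0$ and $\overline{\sigma t_V}=\sigma t_{V^\vee}$ everywhere.*

*Proof.* First, all weights are at most $2$. Take $\Sigma$ to contain the points where some weight is nonzero. In (1) we then have $R_n=O(\varepsilon^n)$ and $|\alpha|=1$. If the largest of the numbers $\varepsilon|\beta|$, $|\nu|$ exceeded $\varepsilon$, all terms of that modulus would have negative coefficients. They could not cancel, a contradiction.

Translate the point under study to $0$. The generalised eigenvectors of $F$ in $\mathbb C((z))^\rho$ span a free $\mathbb C[z^{\pm1}]$-module, graded by eigenvalue. Stable lattices correspond to graded $\mathbb C[z]$-lattices. By the graded elementary divisor theorem, the completion of $\Lambda_0^+$ has a basis of generalised eigenvectors $v_i$ such that the vectors $z^{d_i}v_i$ form a basis of the completion of $\Lambda_0^-$. Let $\lambda_i$ be the eigenvalue of $v_i$.

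For $\mathcal D$ we have $d=-1$ and $\lambda=\varepsilon^{-1/2}$, of weight $1$. Apply the bound above to the minimal module of $V^{\otimes k}\otimes\mathcal D^{\otimes kd_i}$. The basis vector built from $v_i^{\otimes k}$ has total exponent $d=0$, so
$$k(\operatorname{wt}\lambda_i+d_i)\le2 .$$
Letting $k\to\infty$, and doing the same for $V^\vee$, gives $\operatorname{wt}\lambda_i=-d_i$.

The eigenvalues on the fibre of any stable lattice lie in $\bigcup_i\varepsilon^{\mathbb Z}\lambda_i$. At a nonsingular point all $d_i$ vanish. This proves the first two assertions.

On the minimal lattice the eigenvalues are $\mu_i=\lambda_i\varepsilon^{\max(0,-d_i)}$, of weight $-|d_i|$. On $V^\vee$ they are $\varepsilon^{|d_i|}/\mu_i$, and $\sigma(\varepsilon^{|d_i|}/\mu_i)=\overline{\sigma\mu_i}$. ∎

Say that a sequence $s_n$ has *class* $c\in\mathbb R/\mathbb Z$ if, for some $k$ and all sufficiently divisible $n$, $N_n^{k/2}s_n$ is a fixed finite linear combination of powers $\lambda^n$ with $\operatorname{wt}\lambda\in c$. Sequences of different classes are linearly independent.

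A family of functions on the groups $G_n$ has class $c$ if it does at each point. If it is supported on a fixed finite subset of $K/L$, then $\mathfrak F$ visibly preserves its class. By Lemma 8, a pure module of weight $w$ has trace function of class $w$.

**Theorem 9.** *Let $V$ be pure of weight $w$.*

*(a) $\mathfrak Ft_V$ has class $w$.*

*(b) If neither $V$ nor $\widehat V$ has a nonzero torsion subquotient, then $\widehat V$ is pure of weight $w$.*

*Proof.* Normalise $w=0$ and induct on the length of $V\ne0$ over $\mathcal A$. The difference $t_V-t_{V^{\min}}$ is finitely supported of class $0$. So we may assume $V$ minimal. In (b) this is automatic.

By Lemma 8, $\overline{\sigma\mathfrak Ft_V(y)}=\sigma\mathfrak Ft_{V^\vee}(-y)$. Thus $\widehat V/\text{torsion}$ is a direct summand of a real module. By Proposition 7 it has a filtration with pure factors $P_i$, of weights $w_i$. By Proposition 4,
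$$\mathfrak Ft_V=\sum_it_{P_i^{\min}}+\sum_cg_c,$$
where the sums are finite and $g_c$ is finitely supported of class $c$.

*Case 1: every $P_i^{\min}$ is shorter than $V$.* Put $h_c=g_c+\sum_{w_i\in c}t_{P_i^{\min}}$. By induction, $\mathfrak Fh_c$ has class $c$. But $\sum_c\mathfrak Fh_c(u)=t_V(-u)$ has class $0$. So $\mathfrak Fh_c=0$ at each point, for sufficiently divisible $n$, whenever $c\ne0$.

We need this vanishing at all levels $n$. By Proposition 4, $\sqrt{N_n}\,\mathfrak Fh_c$ is at each point an integer combination of exponentials. To exclude cancellation that occurs only for divisible $n$, we prove (a) in the following stronger form, which we also use as the induction hypothesis: after one fixed base change, at every $u\in G_m$ the exponential expression of the stated class holds for *all* multiples $n$ of $m$.

Lemma 8 gives this form for $t_V$ and the $t_{P_i^{\min}}$. It holds for the $g_c$ and their transforms once their supports lie in $G_1$. Only finitely many base changes are involved. Linear independence now gives $\mathfrak Fh_c=0$ identically for $c\ne0$. Hence $h_c=0$ and $\mathfrak Ft_V=h_0$, which is (a) in the stronger form.

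Under the hypothesis of (b), each $P_i$ inherits that hypothesis. By induction $\widehat P_i$ is a nonzero pure module of weight $w_i$. Since $\sum_it_{\widehat P_i}(u)=t_V(-u)$ and all multiplicities are positive, every $w_i$ is $0$.

*Case 2: some $P_i^{\min}$ has the same length as $V$.* Then $\widehat V=P_i^{\min}$ and $\mathfrak Ft_V=t_{\widehat V}$. For a nonzero minimal module $P$, pure of weight $\omega$, we have
$$\limsup_n\Big(\sum_{u\in G_n}|\sigma t_{P,n}(u)|^2\Big)^{1/n}=\varepsilon^{1+\omega}.$$
To see this, normalise $\omega=0$ and apply Lemmas 5 and 8 to $P\otimes P^\vee$. By Plancherel's formula the sums for $V$ and $\widehat V$ agree. So $w_i=0$, and Lemma 8 gives both (b) and the stronger form of (a). ∎

## 6. The module of a state sum

The identity $E(\ell\cdot u)=N_n^{-1}\sum_{s,t}E(s)\langle t;s-\ell\cdot u\rangle$ preserves our normalisation. Using it, we put any datum in *normal form*, meaning that $\ell_j=e_j$ for $j\le m\le r$. Write $S_Q$ for the resulting sum.

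In normal form, nondegeneracy says that there is no $\xi\ne0$ such that $\eta=Q\xi$ satisfies
$$\eta_j=0\ \ (j>m),\qquad \eta_j=0\ge\xi_j\ \text{ or }\ \xi_j=0\ge\eta_j\ \text{ or }\ \xi_j=\eta_j\ge0\ \ (j\le m).\tag{2}$$
Eliminating the auxiliary variables recovers the definition in §1.

By (S), $\overline{\sigma E(u)}=\sigma(\langle u\rangle E(-u))$ for all $u$, including $0$. Substituting $u\mapsto-u$ gives, for any datum,
$$\overline{\sigma S_Q(y)}=\sigma S_{Q^*}(y).\tag{3}$$

Let $M$ be the product of the $\mathcal D(z_j)$, $j\le m$, with the Gaussian modules defining $\langle u\rangle_Q$. Then $S_Q=\mathfrak Ft_M$. We have
$$T_i=c_i\,x^{-Qe_i}D_i,\qquad c_i\in\pm q^{\mathbb Z}.$$
Here $D_i$ is the substitution $x_i\mapsto qx_i$, followed by multiplication by $1-x_i$ if $i\le m$. The vector $\mathbf 1$ generates $M$ under the $x_i^{\pm1}$ and $T_i^{\pm1}$, and
$$(D_j-1+x_j)\mathbf 1=0\ \ (j\le m),\qquad(D_j-1)\mathbf 1=0\ \ (j>m).\tag{4}$$

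A *wall* is a set $\{w\in\mathbb C^r:v\cdot w\in L\}$ with $v\in\mathbb Z^r\setminus0$.

**Lemma 10.**

*(a) $\widehat M$ is locally finitely generated everywhere. It is finitely generated and projective after removing finitely many walls, that is, after inverting $T^v-q^k$ for finitely many $v$ and all $k\in\mathbb Z$.*

*(b) If $Q$ is nondegenerate, no walls are needed.*

*(c) If $\widehat M$ has torsion, then $Qv=0$ for some $v\in\mathbb Z^r\setminus0$ with $v_1=\dots=v_m=0$.*

*Proof.* For a unit vector $\xi$, set $\deg x^k=\xi\cdot k$ and $\deg T_i=0$. Then $\deg D_j=\eta_j$, where $\eta=Q\xi$. "Lower terms" means a finite sum $\sum p_l(T)x^l\mathbf 1$ with $\xi\cdot l<0$.

If (2) fails, one of the relations (4) has a unique term of highest degree. Dividing by it expresses $\mathbf 1$ as lower terms.

Suppose (2) holds. For each $j$ with $(\xi_j,\eta_j)\ne0$, let $X_j$ be the monomial of degree zero among $D_j$, $x_j$, $x_j^{-1}D_j$. By (4), $X_j\mathbf 1=\pm\mathbf 1+$ lower terms, and likewise for $X_j^{-1}$.

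The conditions $(v_j,(Qv)_j)\in\mathbb R(\xi_j,\eta_j)$ for all $j$ define a rational subspace containing $\xi$. Choose an integer vector $v$ in it with $v\cdot\xi>0$. Up to a scalar in $\pm q^{\mathbb Z}$, $T^v$ is a monomial in the $X_j$. So $(T^v-c)\mathbf 1$ equals lower terms, for some $c\in\pm q^{\mathbb Z}$. Doubling $v$, we may take $c\in q^{\mathbb Z}$.

Multiply the relation obtained by $x^k$. It expresses $x^k\mathbf 1$, or $(q^{-k\cdot v}T^v-c)x^k\mathbf 1$, in terms of vectors $x^{k+l}\mathbf 1$. When $|k|$ is large and $k/|k|$ is near $\xi$, we have $|k+l|<|k|$. Also $k\cdot v$ is then large, so $q^{-k\cdot v}T^v-c$ is a unit at any prescribed point.

Compactness of the sphere and induction on $|k|$ give the finite generation in (a) and (b). The Fitting ideals are invariant under all substitutions $T_i\mapsto qT_i$. A Laurent polynomial ring has no nonzero proper invariant ideal, and neither have our localisations of it. Projectivity follows.

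For (c), part (a) shows that torsion yields $f\ne0$ with $T^vf=q^kf$ for some $v\ne0$. Then
$$f(x)/f(q^vx)=\text{const}\cdot x^{-Qv}\prod_{j\le m}(x_j;q)_{v_j}.$$
Summing orders along the divisors $x_j\in q^{\mathbb Z}$ gives $v_j=0$ for $j\le m$. Comparing leading monomials then gives $Qv=0$. ∎

**Restriction to lines.** Let $y\in G_1^r$ and $v\in\mathbb Z^r\setminus0$. Suppose the line $w=y+sv$ lies in none of the walls for $Q$ or $Q^*$. It meets these walls in finitely many $s$ modulo $L$.

Let $V_{y,v}$ be the pullback of $\widehat M$ to the line, modulo torsion. By Lemma 10(a) it is holonomic: take generators off the walls, and add local generators at one point of each remaining orbit. By Proposition 4, the operator $F_{y,1}$ makes it a Weil module, with trace function $S_Q(y+sv)$ off the walls.

By (3), its direct sum with the corresponding module for $Q^*$ is real. So, after base change, **$V_{y,v}$ has a filtration with pure factors.**

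## 7. Proof of Theorem 1

Part 1 follows from Proposition 4(a) and Lemma 10(a).

For the other parts we change $Q$ by matrices of rank one. Put $g_n^\pm=N_n^{-1/2}\sum_s\langle s\rangle^{\pm1}$, so that $g_n^+g_n^-=1$. The modules $\mathcal G^{\pm1}$ and their Fourier transforms are free of rank one. By Theorem 9(b) and Lemma 8, $g_n^\pm$ is the $n$-th power of a number of weight $0$. Completing the square gives
$$S_{Q\pm vv^T}(y)=g^\pm_n\,N_n^{-1/2}\sum_{s\in G_n}\langle s\rangle^{\mp1}S_Q(y+sv).\tag{5}$$

### Integral weights

We induct on $r$, allowing all powers of $\gamma$. The case $r=0$ is trivial.

**Specialisation.** *If $S_Q$ has class $0$ off finitely many walls, then the eigenvalues of $S_Q(y)$ have integer weights for every $y$.*

Suppose first that $\widehat M$ has torsion. By Lemma 10(c), after a change of basis in the last $r-m$ variables, $u_r$ occurs only in $\langle u_r;y_r\rangle$. So $S_Q(y)$ is zero or $\sqrt{N_n}$ times a sum in $r-1$ variables, and induction applies.

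Now suppose $\widehat M$ is torsion-free. By Proposition 4(a), it suffices to treat an eigenvalue $\lambda$ on its fibre at $y$. The eigenvalues on $\mathfrak m^k\widehat M/\mathfrak m^{k+1}\widehat M$ tend to $0$ as $k\to\infty$. So the completion of $\widehat M$ at $y$ contains a generalised $\lambda$-eigenvector $f\ne0$.

Embed the localisation of $\widehat M$ in a free module, so that $f$ becomes a nonzero vector of power series. Choose $v\in\mathbb Z^r$ transverse to all the walls involved, with $f(y+sv)\ne0$. Then $f$ has nonzero image in the completion of $V_{y,v}$ at $s=0$. Hence $\lambda$ lies in $\varepsilon^{\mathbb Z}$ times an eigenvalue on the fibre of $V_{y,v}$ at $0$.

The pure factors of $V_{y,v}$ have integer weights, by the hypothesis at a general point of the line. Lemma 8 gives $\operatorname{wt}\lambda\in\mathbb Z$.

**Changing $Q$.** Suppose $S_Q$ has class $0$ everywhere. Take $y$ off the walls for $Q$ and $Q^*$, and take any $v\ne0$. The pure factors of $V_{y,v}$ have integer weights. Its trace function differs from $S_Q(y+sv)$ by a finitely supported function of class $0$.

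Apply Theorem 9(a) to these factors tensored with $\mathcal G^{\mp1}$. By (5), $S_{Q\pm vv^T}(y)$ has class $0$. Specialisation extends this to all $y$.

For $Q=0$ the sum is a product of factors $\mathfrak FE$ and $\mathfrak F1$. These have class $0$ by Theorem 9(a). The matrices $vv^T$ generate the additive group of symmetric integer matrices. So all weights are integers, for every $Q$.

### Units

The $S_n(y)$ are algebraic, so the roots $\lambda$ of their minimal recurrence are algebraic. Let $|\cdot|_{\mathfrak p}$ be a nonarchimedean absolute value extending the usual $p$-adic one. We have $|\varepsilon^n-1|_{\mathfrak p}\gg1/n$. So by (S), $|S_n(y)|_{\mathfrak p}$ grows at most polynomially in $n$.

By Vandermonde inversion, each $\lambda^n$ is a fixed linear combination of finitely many of $S_n,S_{n+1},\dots$. Hence $|\lambda|_{\mathfrak p}\le1$, and $\lambda$ is an algebraic integer. Since $\sigma\lambda\cdot\overline{\sigma\lambda}\in\varepsilon^{\mathbb Z}$, it is a unit. This proves part 2.

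### The Riemann hypothesis

Let $Q$ be nondegenerate. By Lemma 10(b) and Proposition 4(b), $S_n(y)=\sum_{i=1}^\rho\lambda_i^n$, where $\rho$ is the rank of $\widehat M$. This module is defined over $\mathbb Q(q)$, and $q$ is transcendental by the Gelfond–Schneider theorem. So $\rho$ is independent of $\gamma$ and $y$.

Call a nondegenerate $Q$ *good* if all its weights vanish, for all $y\in(K/L)^r$. We must show that every nondegenerate $Q$ is good.

We use the following form of Theorem 9(b). Suppose $V$ is pure of weight $0$, has no nonzero torsion subquotient, and is finitely generated over $\mathbb C[T^{\pm1}]$. A nonzero torsion $\mathcal A$-module has infinite support, so it is not finitely generated over $O$. Thus $\widehat V$ has no torsion subquotient, is free over $O$, and has no singular points. By Theorem 9(b) and Lemma 8, $\mathfrak Ft_V$ has weight $0$ at every point.

**(i) $Q=2I$ is good.** It is nondegenerate, and its sum is a product of Fourier transforms of the trace functions of $\mathcal D\otimes\mathcal G^2$ and $\mathcal G^2$. These modules are minimal of rank one, hence simple. They are finitely generated over $\mathbb C[T^{\pm1}]$ by Lemma 10(b).

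**(ii) If $Q$ is good and $Q'=Q\pm vv^T$ is nondegenerate, then $Q'$ is good.** Assume $v\ne0$. The module $V=V_{y,v}\otimes\mathcal G^{\mp1}$ is pure of weight $0$ and finitely generated over $O$. By (5), it suffices to show that $V$ is finitely generated over $\mathbb C[T^{\pm1}]$.

Put $X=e(s)$. As a space, $V=M\otimes\mathbb C[X^{\pm1}]$, with the tensor product taken through $T_i\mapsto e(y_i)X^{v_i}$. It is spanned by the subspaces $M\otimes X^j$ for finitely many $j$.

Up to a scalar, $T$ sends $f\otimes X^j$ to $x^{-v}f\otimes X^{j\pm1}$. So $T^{\pm v_i}$ acts on $M\otimes X^j$ as a nonzero multiple of $x^{\mp v_iv}T_i$. Up to scalars, these are the operators $T_i$ for $Q'$. Lemma 10(b) for $Q'$ gives the required finite generation.

**(iii) If $Q$ is nondegenerate, so is $Q_t=Q+tvv^T$ for all but finitely many $t$.** The pairs $(\xi,\eta)$ satisfying (2) form finitely many cones, each contained in a Lagrangian subspace of $\mathbb R^{2r}$. Suppose nonzero pairs $(\xi,Q_t\xi)$ and $(\xi_1,Q_{t_1}\xi_1)$ lie in the same cone. Their symplectic pairing vanishes, so
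$$(t-t_1)(v\cdot\xi)(v\cdot\xi_1)=0 .$$
The last two factors are nonzero because $Q$ is nondegenerate. So each cone excludes at most one value of $t$.

**(iv) Conclusion.** Step (ii), applied to $kv$, changes $t$ by $\pm k^2$. Every integer can be written as $c^2+a^2-b^2$ with $c$ arbitrarily large. So by (iii), goodness passes between any two nondegenerate integer matrices on a line $Q+\mathbb Zvv^T$.

The matrices $vv^T$ for $v=e_i$ and $v=e_i+e_j$ $(i<j)$ form a basis of the symmetric integer matrices. Take any nondegenerate $Q$, together with $2I$. By (iii), we can change their first coordinates in this basis to a common value while keeping both nondegenerate. Do the same for the second coordinate, and so on. The two matrices end up equal, so $Q$ is good. This proves part 3.

Finally, $\overline{\sigma\lambda_i}=\sigma(\lambda_i^{-1})$, so part 4 follows from (3). ∎

## References

[AK] J. E. Andersen, R. Kashaev, *Complex quantum Chern–Simons*, arXiv:1409.1208.

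[BS] R. Bieri, R. Strebel, *Valuations and finitely presented metabelian groups*, Proc. London Math. Soc. 41 (1980).

[DC] J. DiCapua, *Shimura reciprocity for real quadratic fields*, arXiv:2610.02419.

[De] P. Deligne, *La conjecture de Weil II*, Publ. Math. IHÉS 52 (1980).

[Dw] B. Dwork, *On the rationality of the zeta function of an algebraic variety*, Amer. J. Math. 82 (1960).

[GRW] S. Garoufalidis, D. Radchenko, C. Wheeler, *Real quadratic fields and finite quantum dilogarithms II: traces of quantum modular cocycles*, arXiv:2611.12257.

[HC] M. Herradón Cueto, *The local information of difference equations*, arXiv preprint (2018).

[Ka] N. Katz, *L-functions and monodromy: four lectures on Weil II*, Adv. Math. 160 (2001).

[Ke] G. Kempf, *Instability in invariant theory*, Ann. of Math. 108 (1978).

[La] G. Laumon, *Transformation de Fourier, constantes d'équations fonctionnelles et conjecture de Weil*, Publ. Math. IHÉS 65 (1987).

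[MP] J. McConnell, J. Pettit, *Crossed products and multiplicative analogues of Weyl algebras*, J. London Math. Soc. 38 (1988).

[RR] S. Ramanan, A. Ramanathan, *Some remarks on the instability flag*, Tôhoku Math. J. 36 (1984).

[Ru] D. Ruelle, *Zeta-functions for expanding maps and Anosov flows*, Invent. Math. 34 (1976).

[RW] D. Radchenko, C. Wheeler, *Real quadratic fields and finite quantum dilogarithms I*, arXiv:2609.21892.

[RW2] D. Radchenko, C. Wheeler, preprint on the rank one Stark conjectures for real quadratic fields (2026), as cited in [GRW, §1.2].
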